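# Quasi-Polynomial Lower Bounds for Self-Avoiding Polygons and Bridges in Every Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies the numbers of self-avoiding polygons and bridges of length $n$ in $\mathbb Z^d$. We prove that both are at least $\mu^n\exp(-C\log^2 n)$, where $\mu$ is the connective constant, for every $d\ge2$ and every admissible length. This replaces the stretched-exponential loss that dates from the 1960s. We also prove that the conjectured bound $n^{-C}\mu^n$ holds at some length in every interval $[n/2,n]$. The proof splits a polygon in two along a chord, and bounds the total weight of the available chords by importance sampling with auxiliary random polygons. An improved rate in Kesten's ratio limit theorem follows.

**Keywords.** Connective constant; Hammersley–Welsh bound; Ratio limit theorem; Self-avoiding bridge; Self-avoiding polygon

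## 1 Introduction

Self-avoiding walks and polygons are the standard lattice models of linear and ring polymers (Madras and Slade, 1993). Let $c_n$, $b_n$ and $p_n$ be the numbers of self-avoiding walks, bridges and polygons of length $n$ in $\mathbb Z^d$, up to translation. The three sequences have the same exponential growth rate $\mu$, with $n$ even in the case of polygons. The ratios $b_n/\mu^n$ and $p_n/\mu^n$ are predicted to decay as powers of $n$; see, e.g., Hammond (2018).

Upper bounds on these ratios come from joining two objects into one. Lower bounds are harder, because a piece of a polygon or bridge need not resemble either. The work of Hammersley (1961), Hammersley and Welsh (1962) and Kesten (1963) gives the lower bound $\exp(-C\sqrt n)$. The underlying unfolding argument was refined by Kesten (1964) for $d\ge3$, and by Hutchcroft (2018) and Arikök et al. (2026) for all $d$, but the loss in these refinements is still a stretched exponential. The lace expansion gives much sharper information on $c_n$ when $d\ge5$ (Hara and Slade, 1992), and does not apply in lower dimensions.

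A second source of lower bounds is the divergence of $\sum_n b_n\mu^{-n}$ (Kesten, 1963). It yields a power law along some subsequence, which may be very sparse. Duminil-Copin et al. (2020) need such a bound for polygons, and its availability only along a subsequence is what restricts their theorem on $\mathbb Z^2$ to special lengths. More recently, Lu (2026) proves $\log(c_n/\mu^n)\le\exp(C\sqrt{\log n})$ for $d=2$. That paper also obtains lower bounds for planar bridges and polygons of prescribed length, and an error $n^{-1/2+o(1)}$ in the two-step ratio limit. We know of no bound better than a stretched exponential that holds at all lengths when $d=3$ or $d=4$.

This article gives such a bound in every dimension. Our first contribution is to prove that
$$b_n\ge \mu^n\exp(-C\log^2n),\qquad p_n\ge\mu^n\exp(-C\log^2n),$$
with $n\ge4$ even in the second inequality. The second contribution is to show that the lengths at which a power law holds have no large gaps: there is one in every interval $[n/2,n]$. The third contribution is the tool behind both results, a way of cutting a polygon into two shorter polygons at polynomial cost. The fourth is the rate $\log n/\sqrt n$ in the ratio limit theorem for polygons and bridges. We do not prove the conjectured power law at every length.

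Bounds of the form $\exp(-C\log^2n)$ are known for lattice trees (Janse van Rensburg, 1992) and polyominoes (Bui, 2024). Their proofs cut a tree at a central point. A polygon has no such point, and after two cuts each half must be closed up while avoiding itself. Solving this problem is the main part of the paper.

Several ingredients are borrowed. We turn bridges into polygons by cyclic shifts, as in Madras and Slade (1993, Section 3.2). We slide polygons into contact, as in Madras (1995), and connect objects through a grid of boxes, as in Duminil-Copin et al. (2014). Minkowski sums are used to describe the free positions of a moving shape, as in motion planning (Lozano-Pérez, 1983). Finally, we treat the random inputs of an estimator of an intractable sum as extra variables, which is a standard device in Monte Carlo (Beaumont, 2003; Andrieu and Roberts, 2009).

Section 2 fixes the notation and recalls the classical results that we use. Section 3 states and derives the main results. Section 4 gives two applications and Section 5 concludes. The Appendix contains the technical proofs.

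## 2 Bridges and polygons

Fix $d\ge2$. A *walk* $\gamma=(\gamma_0,\dots,\gamma_n)$ is a self-avoiding nearest-neighbour path in $\mathbb Z^d$, and $|\gamma|=n$ is its length. A *polygon* is a cycle of the lattice, and its length is its number of edges. An *arc* of a polygon is a walk contained in it. We write $p_n$ for the number of unrooted, unoriented polygons of length $n$ up to translation.

A *direction* is one of the vectors $\pm e_1,\dots,\pm e_d$. A walk is an *$e$-bridge* if $e\cdot\gamma_0<e\cdot\gamma_j\le e\cdot\gamma_n$ for $1\le j\le n$. It is a *weak $e$-bridge* if this holds with $\le$ in place of $<$. Its *span* is $e\cdot(\gamma_n-\gamma_0)$. We write $b_n$ for the number of $e_1$-bridges of length $n$ that start at $0$. The *width* of a set in direction $e$ is the range of $e\cdot x$ on it, and its *extent* is the largest of its widths.

The *weight* of a walk or polygon is $w(\gamma)=\mu^{-|\gamma|}$, where $\mu=\lim c_n^{1/n}$. The weight of a family is the sum of the weights of its members. Put
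$$\beta_n=b_n\mu^{-n},\qquad q_n=p_n\mu^{-n}.$$
The letters $C$ and $c$, and the constants in $O(\cdot)$, are positive and depend only on $d$ unless stated otherwise.

The main theorems use three classical facts (Madras and Slade, 1993, Section 1.2, Theorem 3.2.4 and Corollary 3.2.5):
$$\mu^{-n}\le\beta_n\le1,\qquad \beta_{n+m}\ge\beta_n\beta_m,\tag{1}$$
$$q_{2n+2}\ge c\,n^{-d-3}\beta_n^2\qquad(n\ge1),\tag{2}$$
$$q_n\ge\exp(-C\sqrt n)\qquad(n\ge4\text{ even}).\tag{3}$$

## 3 Lower bounds by splitting along chords

This section derives the following two results.

**Theorem 1.** *Let $n\ge2$ and $k\ge1$ be integers. There is an integer $m\in[(1-2^{-k})n,\,n]$ with $b_m\ge n^{-Ck}\mu^m$. If $n\ge4$ is even, there is also an even $m$ in this interval with $p_m\ge n^{-Ck}\mu^m$.*

Taking $k=1$ gives a power law in every interval $[n/2,n]$. Taking the least $k$ with $2^k>n$ forces $m=n$, and gives the next theorem.

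**Theorem 2.** *For every $d\ge2$, we have $b_n\ge\mu^n\exp(-C\log^2n)$ for all $n\ge2$, and $p_n\ge\mu^n\exp(-C\log^2n)$ for all even $n\ge4$.*

The proof supposes that bridges are scarce at all lengths comparable to some $L$. We show that every longer polygon either splits into two polygons or decomposes into many scarce pieces. Polygons then become exponentially scarce beyond length $L$, which contradicts (3).

### 3.1 Cutting a polygon into exposed pieces

An endpoint of a walk is *exposed* if it minimizes $e\cdot x$ over the walk for some direction $e$. A walk is *exposed* if both its endpoints are. Let $u_n$ be the weight of the exposed walks of length $n$ from $0$. The lemmas of this section are proved in the Appendix.

**Lemma 1.** *For $n\ge1$, we have $u_n+q_n\le Cn^{d+1}\big(\beta_{n+2}+\beta_{2n+3}^{1/2}\big)$. In particular, $u_n\le Cn^{d+1}$.*

**Lemma 2.** *Let $r\ge1$ be an integer. A polygon of extent at least $2r$ can be cut into exposed arcs of extent less than $2r$, at least a quarter of which have extent at least $r$.*

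Put $K=4(d+6)$. Let $L$ be a large integer and let $1\le\ell\le L$. Call $s\in\{1,2,4,\dots\}$ *good* if the exposed walks from $0$ with length at most $\ell$ and extent in $[s,2s)$ have weight at least $L^{-K}$.

From now on, $r$ denotes the smallest power of two that is not good. Since $s=1$ is good and no $s>\ell$ is, we have $2\le r\le2\ell$.

### 3.2 Splitting a polygon along a chord

For vertices $a,a'$ of a polygon $Q$, let $\delta_Q(a,a')$ be their distance along $Q$. A *chord* of $Q$ is a walk that meets $Q$ exactly in its two endpoints. It is an *$L$-chord* if it has length at most $L/2$ and its endpoints satisfy $\delta_Q\ge L$. Let $H(Q)$ be the total weight of the $L$-chords of $Q$.

Two chords with the same endpoints close up the two halves of $Q$. This gives the following inequality.

**Lemma 3.** *Summing over polygons of length $n$ up to translation,*
$$\sum_Qw(Q)H(Q)^2\le4n^8\max\{q_{n_1}q_{n_2}:\ L\le n_1,n_2<n,\ n_1+n_2\ge n\}.$$

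The central result is a lower bound on $H(Q)$ that holds for each individual polygon. Given $M$, call $Q$ *crowded* if it has an arc of length greater than $ML$ and extent less than $2r$.

**Proposition 1.** *There are $\varepsilon\in(0,1)$ and positive integers $M$ and $B$, depending only on $d$, with the following property. If $L$ is large and $\ell=\varepsilon L$, then every crowded polygon satisfies $H(Q)\ge L^{-B}$.*

The proof is in the Appendix. We cannot evaluate $H(Q)$, which is a sum over walks in the complement of an arbitrary polygon. Instead we draw a few random polygons at each scale up to $r$, and call them probes. If two probes can be placed against $Q$ and joined to each other, their four arcs provide two chords. The probability of this event is therefore at most $L^CH(Q)^2$. A topological argument shows that for crowded $Q$ the event is certain, unless $Q$ has an $L$-chord of bounded length.

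**Remark 1.** Each chord is assembled from a bounded number of pieces, even when it must approach $Q$ through a narrow opening. Approaching $Q$ one scale at a time would take about $\log L$ pieces, and would not give a polynomial bound.

### 3.3 Excluding a gap in the lengths

Take $\varepsilon$, $M$, $B$ and $\ell=\varepsilon L$ from Proposition 1, and put
$$S=2B+26,\qquad N=2M(S+1),\qquad G=2(d+4+K+S).$$

**Proposition 2.** *For every large $L$ there is an integer $n\in[\varepsilon L,3NL]$ with $\beta_n>L^{-G}$.*

*Proof.* Suppose not. Lemma 1 then gives, for large $L$,
$$u_n+q_n\le L^{d+2-G/2}=L^{-K-S-2}\qquad(\varepsilon L\le n\le NL).\tag{4}$$

We first bound the weight of the polygons of length $n>NL$ that are not crowded. By Lemma 1, the exposed walks from $0$ of length at most $ML$ have weight at most $L^{d+3}$. Those among them with extent in $[r,2r)$ have weight at most
$$L^{-K}+ML\cdot L^{-K-S-2}\le2L^{-K}.$$
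Here we use that $r$ is not good for the lengths up to $\ell$, and (4) for the remaining lengths.

A polygon of length $n>NL$ that is not crowded has extent at least $2r$. Lemma 2 cuts it into $k$ exposed arcs. Each has length at most $ML$, so $k\ge n/(ML)$. The sequence of arcs, each translated to start at $0$, determines the polygon up to translation. There are at most $2^k$ choices for the set of arcs with extent at least $r$. These polygons therefore have weight at most
$$\sum_{k\ge n/(ML)}2^kL^{(d+3)k}(2L^{-K})^{k/4}\le\sum_{k\ge n/(ML)}L^{-2k}\le L^{-n/(ML)}\le L^{-S-1}\exp(-n/L).\tag{5}$$
The last step uses $n/(2ML)\ge S+1$ and $\log L\ge2M$.

We now show by induction on $n$ that
$$q_n\le L^{-S}\exp(-n/L)\qquad(L\le n\le L^3).\tag{6}$$
For $n\le NL$ this follows from (4). Let $NL<n\le L^3$. By Proposition 1, Lemma 3 and the induction hypothesis, the crowded polygons of length $n$ have weight at most
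$$L^{2B}\cdot4n^8\cdot L^{-2S}\exp(-n/L)\le L^{-S-1}\exp(-n/L).$$
Adding (5) proves (6).

For the even $n\in\{L^3-1,L^3\}$, (6) gives $q_n\le\exp(1-L^2)$. But (3) gives $q_n\ge\exp(-CL^{3/2})$. This is a contradiction for large $L$. ∎

*Proof of Theorem 1.* There is a constant $A\ge2$ such that for every integer $n\ge1$ some integer $m\in[n/A,n]$ satisfies $\beta_m\ge(2n)^{-A}$. For large $n$ this is Proposition 2 with $L=\lfloor n/(3N)\rfloor$. For the finitely many other $n$, take $m=n$ and use (1).

Subtract such an $m$ from $n$, and repeat with the remainder. Each step multiplies the remainder by at most $1-1/A$. After at most $\lceil Ak\rceil$ steps, the remainder is at most $2^{-k}n$. By (1), the sum $m$ of the subtracted lengths satisfies
$$\beta_m\ge(2n)^{-A\lceil Ak\rceil}.$$
This proves the statement for bridges. For polygons, apply the same bound to $(n-2)/2$ and use (2). ∎

## 4 Applications

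### 4.1 Approximating the connective constant

By (1), $b_n^{1/n}$ is a lower bound for $\mu$. Theorem 2 shows that its error satisfies
$$0\le\mu-b_n^{1/n}\le C\,\frac{\log^2n}{n}.$$
The classical estimate gives an error $O(n^{-1/2})$, and the predicted error has order $(\log n)/n$.

### 4.2 The ratio limit theorem

Kesten (1963) proved that the two-step ratios converge to $\mu^2$. Inserting Theorem 2 into his argument gives the following rate.

**Corollary 1.** *For every $d\ge2$, both $b_{n+2}/b_n$ and, for even $n$, $p_{n+2}/p_n$ equal $\mu^2+O(\log n/\sqrt n)$.*

*Proof.* Let $a_n=b_n$, or, for odd $n$, let $a_n=(n+1)p_{n+1}/d$, which counts the walks of length $n$ from $0$ to $e_1$. Put $\phi_n=a_{n+2}/a_n$. Kesten's inequality states that
$$\phi_n\phi_{n+2}\ge\phi_n^2-C/n$$
for large $n$ (Madras and Slade, 1993, Theorem 7.3.2). We also use $p_n\le p_{n+2}$ and $p_n\le(d-1)\mu^n$ (ibid., Section 3.2).

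Since $\phi_n\ge1$, the numbers $\psi_n=\log(\phi_n/\mu^2)$ satisfy $\psi_{n+2}\ge\psi_n-C/n$. Theorem 2 gives $|\log(a_n\mu^{-n})|\le C\log^2n$. With $j=\lfloor\sqrt n\log n\rfloor$, telescoping gives
$$j\psi_n-\frac{Cj^2}{n}\le\sum_{i=0}^{j-1}\psi_{n+2i}\le C\log^2n,\qquad j\psi_n+\frac{Cj^2}{n}\ge\sum_{i=1}^{j}\psi_{n-2i}\ge-C\log^2n.$$
Hence $|\psi_n|\le C\log n/\sqrt n$. ∎

## 5 Conclusions

The numbers of self-avoiding polygons and bridges in $\mathbb Z^d$ are within a quasi-polynomial factor of $\mu^n$ at every admissible length, and within a polynomial factor at some length on every scale. The argument uses lattice symmetries and the simple connectivity of a box, and works in the same way for all $d\ge2$.

Two problems remain. The extra logarithm in Theorem 2 comes from writing $n$ as a sum of $O(\log n)$ favourable lengths, and removing it would give the conjectured power law at every length. The method also gives no new upper bound on $c_n$, because the proof of Proposition 1 needs the crowded arc to be part of a closed curve.

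## Appendix

### Proofs of Lemmas 1–3

*Proof of Lemma 1.* Prepending a step turns a weak bridge into a bridge. Hence the weak bridges of length $j\ge0$ from $0$ have weight at most $2d\mu\beta_{j+1}$. By (1), the concatenations of two weak bridges with total length $n$ have weight at most $Cn\beta_{n+2}$.

This bound covers polygons, which we cut at a lowest and a highest vertex. It also covers the exposed walks whose endpoints are extreme along the same axis. Such a walk is either a weak bridge, or becomes two weak bridges when cut at the opposite extreme.

For any other exposed walk, there are perpendicular directions $e,f$ such that the start minimizes $e\cdot x$ and the end maximizes $f\cdot x$. Fix $e$, $f$ and the endpoint $y$, and let $v$ be the weight of this class. Given two members, follow the first and take a step $f$. Then follow backwards the mirror image of the second in the hyperplane $f\cdot x=f\cdot y+\frac12$.

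This construction is injective. It produces a walk of length $2n+1$ whose endpoints both minimize $e\cdot x$. Thus $v^2\le Cn\beta_{2n+3}$. There are $O(n^d)$ classes, and the lemma follows. ∎

*Proof of Lemma 2.* Call an arc *large* if its extent is at least $r$. First cut the polygon at a minimum and a maximum of a coordinate of largest width. This gives two large exposed arcs.

Suppose that an exposed arc $\gamma$ has extent at least $2r$. Choose a direction $e$ and times $i<j$ at which $h(t)=e\cdot\gamma_t$ is minimal and maximal, with $h(j)-h(i)\ge2r$. Let $m$ be the first time after $i$ with $h(m)=h(i)+r$. Let $\sigma$ minimize $h$ on $[m,j]$, and let $\tau$ maximize $h$ on $[m,\sigma]$.

Cut $\gamma$ at $i\le\tau\le\sigma\le j$ and discard pieces of length zero. All the pieces are exposed. The pieces on $[i,\tau]$ and $[\sigma,j]$ are large, since $h(\tau)\ge h(m)\ge h(\sigma)$.

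This operation raises the number of arcs by at most four, and the number of large arcs by at least one. It can therefore be repeated only finitely often, and at least a quarter of the arcs are large at every stage. ∎

*Proof of Lemma 3.* Let $H(Q;a,a')$ be the weight of the $L$-chords from $a$ to $a'$. By the Cauchy–Schwarz inequality,
$$H(Q)^2\le n^2\sum_{a,a'}H(Q;a,a')^2.$$
Given $L$-chords $\sigma_1,\sigma_2$ from $a$ to $a'$, close the two arcs of $Q$ between $a$ and $a'$ with $\sigma_1$ and $\sigma_2$ respectively. This gives polygons $Q_1,Q_2$ with
$$w(Q_1)w(Q_2)=w(Q)w(\sigma_1)w(\sigma_2).$$
Their lengths lie in $[L,n-L/2]$ and add up to at least $n$.

The triple $(Q,\sigma_1,\sigma_2)$ is determined up to translation by the translation classes of $Q_1,Q_2$ and the position of $\sigma_i$ in $Q_i$. There are at most $2n^2$ positions for each $i$, and at most $n^2$ pairs of lengths. ∎

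### Walks with prescribed geometry

Until $\varepsilon$ is chosen below, $\ell\in[1,L]$ is arbitrary, and no constant depends on $\ell$ or $L$.

Consider a family of walks with a common starting point, or a family of polygons up to translation. Call it *abundant* if its members have length at most $C\ell$ and its weight is at least $L^{-C}$. We use two observations repeatedly.

- An abundant family has an abundant subfamily in which the length, the endpoint and the bounding box are fixed. For polygons, we fix the length and the widths.
- Suppose a construction combines members of boundedly many abundant families, adds $O(1)$ edges, and is at most $L^{O(1)}$-to-one. Then its image is abundant.

**Lemma 4.** *Fix $\eta\in(0,1]$, on which the constants may depend. Let $e$ be a direction and $t$ an integer with $1\le t\le r$.*

*(i) There is an abundant family of $e$-bridges from $0$ to $te$ that stay within $\ell^\infty$-distance $\eta t$ of the axis $\mathbb Re$. We call them $t$-sticks.*

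*(ii) There is an abundant family of polygons whose width in direction $e$ lies in $[t,3t]$ and whose other widths are at most $4\eta t+1$.*

*Proof.* Fix a direction $f$ perpendicular to $e$. We use two operations.

*Doubling.* Start with an abundant family of weak $e$-bridges of span $h$, and fix their endpoint. Take two members and prepend a step $e$ to each. In the second, negate all coordinates perpendicular to $e$. Then concatenate the two. This gives an abundant family of $e$-bridges from $0$ to $(2h+2)e$.

*Closing.* Start with an abundant family of $e$-bridges from $0$ to $me$ that stay within $\ell^\infty$-distance $\rho$ of the axis. For a member $\gamma$, permute the steps cyclically so as to begin at a minimum of $f\cdot\gamma$, and call the result $\gamma^+$. It is self-avoiding, being a translate of part of the concatenation of two copies of $\gamma$. It runs from $0$ to $me$ in the half-space $f\cdot x\ge0$. Define $\gamma^-$ in the same way using a maximum.

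For two members $\gamma_1,\gamma_2$, join the corresponding ends of $\gamma_1^+$ and $\gamma_2^--f$ by two edges. The result is a polygon with width in $[m,3m]$ in direction $e$, and other widths at most $4\rho+1$. The construction is at most $L^{O(1)}$-to-one, so these polygons are abundant. In particular, (ii) follows from (i).

To prove (i), let $s<r$ be a power of two, so that $s$ is good. Cut each walk in the definition of goodness at a minimum and a maximum of a coordinate of largest width. The two outer pieces are exposed, so by Lemma 1 each ranges over a family of weight $L^{O(1)}$. The middle pieces therefore form an abundant family.

By symmetry, we obtain abundant weak $e$-bridges with a fixed span in $[s,2s)$ and extent less than $2s$. Doubling and then closing gives an abundant family of polygons of extent $O(s)$, with a fixed width $W\in[2s,12s]$ in direction $e$.

We next obtain every span $W+k$ with $0\le k\le W$. Call $e\cdot x$ the height of $x$. Place two members $X,X'$ of the last family so that they occupy the heights $[0,W]$ and $[k,W+k]$ and share a vertex. Move $X'$ by unit steps in direction $f$ until the two are first disjoint. Some $v\in X$ is then adjacent to some $v'\in X'$.

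A polygon has at least two lowest and two highest vertices. Choose a lowest vertex $x\ne v$ of $X$ and a highest vertex $x'\ne v'$ of $X'$. Combine the two arcs of $X$ from $x$ to $v$, the edge $vv'$, and the two arcs of $X'$ from $v'$ to $x'$. This gives two weak $e$-bridges of span $W+k$. Together they determine $X$ and $X'$, and the product of their weights is $\mu^{-2}w(X)w(X')$. Hence the weak bridges so obtained are abundant.

Double these, and append one step when an odd span is needed. For every integer $m\in[m_0,2m_0-1]$, where $m_0=2W+2\in[4s,26s]$, we get abundant $e$-bridges from $0$ to $me$ of extent $O(s)$.

Finally, let $s$ be the largest power of two not exceeding $ct$. Here $c=c(d,\eta)$ is so small that $s<r$, $m_0\le t$, and the extents above are at most $\eta t$. Write $t$ as a sum of integers in $[m_0,2m_0-1]$ and concatenate the corresponding bridges. There are at most $t/m_0\le1/(2c)$ terms. If $ct<1$, use the straight segment instead. ∎

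Let $h$ be even. A *port* of the cube $[-h,h]^d$ is a lattice point with one coordinate equal to $\pm h$ and the others at most $h/2$ in absolute value.

**Lemma 5.** *Let $2\le h\le r$ be even. For ports $x,x'$ on different faces, there is an abundant family of walks from $x$ to $x'$ inside $[-h,h]^d$.*

*Proof.* For bounded $h$ a single shortest path suffices, so let $h$ be large. Write $e\cdot x=-h$ and $e'\cdot x'=h$, so that $e'\ne-e$. Put $x''=x'-(h/2)e'$, which lies in $[-h/2,h/2]^d$.

We first draw a polygonal line with lattice vertices. Starting at $x$, move in direction $e$. At $2(d-1)$ evenly spread heights between $-7h/8$ and $-5h/8$, make a sideways move, using each of the other axes twice. These moves can be chosen to have length at least $h/5$, to keep the sideways coordinates in $[-h/2,h/2]$, and to bring them to those of $x''$. Continue in direction $e$ to $x''$, and then go to $x'$, merging the last two segments if $e'=e$.

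This line has $O(1)$ segments and uses every axis. Consecutive segments are perpendicular. Each segment has length at least $ch$, and non-consecutive segments are at distance at least $ch$. The line stays at distance $ch$ from every face, except that its first segment meets the face of $x$ and its last segment meets the face of $x'$.

Let $s=\lfloor c'h\rfloor$, with $c'$ much smaller than $c$. For each direction, fix an abundant family of $s$-sticks, with $\eta=1$ and a common bounding box. For perpendicular directions $f,f'$, a *turn* is such a stick in direction $f$, stopped when it first attains its maximum of $f'\cdot y$. The discarded part is exposed, so turns are abundant by Lemma 1. Pass to a subfamily of turns with a fixed displacement.

Replace each segment of the line by a *run* with the same displacement. A run is a straight concatenation of $s$-sticks, with one stick of span in $[s,2s)$ in the middle. Insert the appropriate turn between consecutive runs. The turns shift the final endpoint by a fixed vector of size $O(s)$. Cancel this shift by changing the span of one run along each axis by $O(s)$. Every run then stays within $O(s)$ of its segment.

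We check self-avoidance. A run together with the following turn is self-avoiding, since it is an initial part of a bridge. Let $f'$ be the direction of the next run. Apart from its first vertex, that run and its own turn lie strictly beyond the end of the preceding turn in direction $f'$. The preceding turn and the $s$-sticks of the preceding run do not pass this level, because of the common bounding box. The middle stick of the preceding run is far from the next run, and so are all earlier runs and turns.

The first run is an $e$-bridge starting at $x$, and the last is an $e'$-bridge ending at $x'$. Hence the walk stays in the cube. It consists of $O(1)$ pieces from abundant families. ∎

### Probes

Let $Q$ be a polygon through $0$, and put $\Omega=[-3r,3r]^d\cap\mathbb Z^d$. From here on, $|\cdot|$ applied to a vector is the Euclidean norm, and $D(z)$ is the Euclidean distance from $z$ to $Q$.

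For each power of two $t\in[8d,r]$ and each axis, take the family of Lemma 4(ii) with $\eta=1/(32d)$. Its members have width in $[t,3t]$ along that axis, other widths at most $t/(4d)$, and Euclidean diameter at most $4t$. Represent each member by a translate containing $0$.

Draw two samples from each of these families, all independently, with probabilities proportional to weight. These $O(\log L)$ random polygons are the *probes*, and $t$ is their *scale*.

For $z\in\Omega$, let $T(z)$ be the Minkowski sum of the vertex sets of all probes of scale at most $D(z)/(1600d)$. An empty sum is $\{0\}$. Then $0\in T(z)$, and every point of $T(z)$ has norm at most $D(z)/100$. Choose $a(z)\in Q$ and $\tau(z)\in T(z)$ to minimize $|z+\tau-a|$, and put
$$\zeta(z)=z+\tau(z),\qquad R(z)=|\zeta(z)-a(z)|.$$
Then $a(z)=z$ for $z\in Q$, and in general
$$0.99D(z)\le R(z)\le D(z),\qquad|z-a(z)|\le1.01D(z).\tag{7}$$

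The open ball with centre $\zeta(z)$ and radius $R(z)$ misses $Q$. More is true. Let $X$ be a probe in the sum $T(z)$, and let $x\in X$ be its summand in a fixed representation of $\tau(z)$. Replacing $x$ by another vertex of $X$ gives another point of $T(z)$. By minimality,
$$|\zeta(z)+x_1-x-q|\ge R(z)\qquad\text{for all }x_1\in X,\ q\in Q.\tag{8}$$
Thus $X$ misses $Q$ whenever it is translated so that $x$ lies in this open ball.

Given a constant $C_1$, say that polygons $X,X'$ *link* the vertices $a,a'$ of $Q$ if they have translates $\bar X,\bar X'$ with the following properties.

- The sets $Q$, $\bar X$ and $\bar X'$ are pairwise disjoint.
- There are distinct vertices $v,y\in\bar X$ and distinct vertices $v',y'\in\bar X'$, with $v$ adjacent to $a$ and $v'$ adjacent to $a'$.
- The walks from $y$ to $y'$ of length at most $C_1\ell$ that meet $Q\cup\bar X\cup\bar X'$ only in their endpoints have weight at least $L^{-C_1}$. We call these walks *connectors*.

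**Lemma 6.** *There are a constant $C_1$ and an integer $\rho_0\ge300$ such that the following holds for every realization of the probes. If $z,z'\in\Omega$ satisfy $|z-z'|\le D(z)/100$ and $|a(z)-a(z')|\ge\rho_0$, then two different probes link $a(z)$ and $a(z')$.*

*Proof.* Drop the argument $z$, and use primes for the quantities attached to $z'$. Put $\rho=|a-a'|$. By (7),
$$R,R'\in[0.98D,1.01D],\qquad|\zeta-\zeta'|\le D/30,\qquad\rho\le3D.$$

*Step 1: two overlapping balls.* Let $\lambda=\min(1,30\rho/D)$, so that $\rho/3\le\lambda D\le30\rho$. Put
$$o=a+\lambda(\zeta-a),\qquad o'=a'+\lambda(\zeta'-a').$$
The open balls with centres $o,o'$ and radii $\lambda R,\lambda R'$ are contained in the original balls, so they miss $Q$. Their radii are at least $\rho/4$, and
$$|o-o'|\le(1-\lambda)\rho+\lambda D/30\le\lambda D/15.$$

Define the concave function $g(x)=\lambda R-|x-o|$, and define $g'$ similarly. Both are lower bounds for the distance to $Q$. On the segment $[o,o']$ we have $g\ge\rho/4$. With $\nu=(\zeta-a)/R$, expanding $|x-o|^2$ gives
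$$g(x)\ge\nu\cdot(x-a)-2|x-a|^2/\rho.\tag{9}$$

*Step 2: placing the probes.* Let $t$ be the largest power of two not exceeding $c_1\rho$, where $c_1=c_1(d)$ is small. Take $\rho_0$ large, so that $t$ is large. Then $t\le r$, and the probes of scale $t$ occur in both $T(z)$ and $T(z')$.

Choose the direction $e$ that maximizes $e\cdot\nu$, so that $e\cdot\nu\ge1/\sqrt d$. Let $X$ be the first probe of scale $t$ for the axis of $e$, and let $x$ be its summand in $\tau$. Put $v=a+e$. Since $\zeta-a$ is a nonzero integer vector,
$$|v-\zeta|^2=R^2-2\|\zeta-a\|_\infty+1<R^2.$$
By (8), the translate $\bar X=X+v-x$ misses $Q$. It lies within distance $5t$ of $a$.

Let $y$ and $y_-$ be vertices of $\bar X$ at which the coordinate in direction $e$ is maximal and minimal. The bounds on the widths of $X$ give
$$\nu\cdot(y-y_-)\ge\frac t{\sqrt d}-\frac t{4\sqrt d}.$$
Squaring (8) with $q=a$ gives
$$\nu\cdot(y_--v)\ge-\frac{(4t)^2}{2R}\ge-\frac{32t^2}{\rho}.$$
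For small $c_1$, these imply $\nu\cdot(y-v)\ge t/(2\sqrt d)$. In particular $y\ne v$. Since $\nu\cdot(v-a)>0$, (9) now gives, again for small $c_1$,
$$g(y+je)\ge\frac{t/4+j}{\sqrt d}\qquad(0\le j\le10\sqrt d\,t).\tag{10}$$

Put $\tilde y=y+10\sqrt d\,t\,e$. Construct $e',\bar X',v',y',\tilde y'$ in the same way from $z'$, using the second probe of scale $t$ for the axis of $e'$. The polygons $\bar X$ and $\bar X'$ are disjoint because $10t<\rho$.

*Step 3: a clear route.* Let $\Gamma$ be the broken line through $y,\tilde y,o,o',\tilde y',y'$. Its length is $O(\rho)=O(t)$.

By (10) and concavity, $\max(g,g')\ge10t$ on the three middle segments. These segments are therefore at distance at least $5t$ from $Q\cup\bar X\cup\bar X'$. The first segment is at distance at least $t/(4\sqrt d)$ from $Q\cup\bar X'$. The last segment is at least as far from $Q\cup\bar X$.

Choose an even $h\ge t/(20d)$ with $2h+1<t/(4d)$. Tile $\mathbb R^d$ with closed cubes of side $2h+1$, centred on a translate of $(2h+1)\mathbb Z^d$. Each tile has diameter less than $t/(4\sqrt d)$. Choose the integer translate, coordinate by coordinate, so that $y$ and $y'$ are within $\ell^\infty$-distance $h/2$ of the centres of their tiles $\Lambda_0$ and $\Lambda_0'$. This is possible because two residues modulo $2h+1$ are at cyclic distance at most $h$.

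Let $\Lambda_1=\Lambda_0+(2h+1)e$ and $\Lambda_1'=\Lambda_0'+(2h+1)e'$. The first segment of $\Gamma$ enters $\Lambda_1$ through a port, and the last segment leaves $\Lambda_1'$ through a port. Call a tile *free* if it contains no vertex of $Q\cup\bar X\cup\bar X'$.

Every tile that meets the part of $\Gamma$ between these two ports is free. For the middle segments this follows from the distance bound. The tiles along the first segment miss $Q\cup\bar X'$ by the distance bound, and miss $\bar X$ because they lie strictly beyond $y$ in direction $e$. The last segment is treated in the same way.

There are $O(1)$ such tiles, and they are connected through common faces. So there is a sequence of $O(1)$ distinct free tiles from $\Lambda_1$ to $\Lambda_1'$ in which consecutive tiles share a face. It contains neither $\Lambda_0$ nor $\Lambda_0'$, since these are not free.

*Step 4: the connectors.* Go from $y$ in direction $e$ to the last lattice layer of $\Lambda_0$ by a stick with $\eta=1/3$. Its span lies in $[h/2,3h/2]$, so it stays in $\Lambda_0$. It misses $Q\cup\bar X'$, and it meets $\bar X$ only in $y$.

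Take one step to the port of $\Lambda_1$. Cross the free tiles in order by Lemma 5, passing from each to the next by the edge that joins the centres of their adjacent lattice faces. Finish with one step and a reversed stick in $\Lambda_0'$. The pieces lie in distinct tiles, so the result is self-avoiding. It consists of $O(1)$ pieces from abundant families, which proves the lemma. ∎

Enlarge $C_1\ge1$ so that every probe has length at most $C_1\ell$. We now fix
$$\varepsilon=1/(10C_1),\qquad\ell=\varepsilon L.$$

**Lemma 7.** *The probability that two different probes link some vertices $a,a'$ with $\delta_Q(a,a')\ge L$ is at most $L^CH(Q)^2$.*

*Proof.* There are $O(\log^2L)$ ordered pairs of probes, so it suffices to treat one of them. Let $\mathcal L$ be the set of values $(X,X')$ of this pair that link some such $a,a'$. The two probes are independent and are drawn from abundant families. Hence
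$$\mathbb P(\mathcal L)\le L^C\sum_{(X,X')\in\mathcal L}w(X)w(X').\tag{11}$$

For each member of $\mathcal L$, fix a choice of $a,a',\bar X,\bar X',v,v',y,y'$. Label the two arcs of $\bar X$ from $v$ to $y$ by $1$ and $2$, and do the same for the two arcs of $\bar X'$ from $y'$ to $v'$. Given connectors $\gamma_1,\gamma_2$, let $\sigma_i$ consist of the edge $av$, arc $i$ of $\bar X$, the connector $\gamma_i$, arc $i$ of $\bar X'$, and the edge $v'a'$.

Each $\sigma_i$ is a chord of length at most $3C_1\ell+2\le L/2$, so it is an $L$-chord. Moreover,
$$w(\sigma_1)w(\sigma_2)=\mu^{-4}w(X)w(X')w(\gamma_1)w(\gamma_2).$$
The pair $(\sigma_1,\sigma_2)$ and the lengths of the four arcs determine $(X,X',\gamma_1,\gamma_2)$. Summing over $\mathcal L$ and over both connectors gives
$$\mu^{-4}L^{-2C_1}\sum_{(X,X')\in\mathcal L}w(X)w(X')\le L^4H(Q)^2.$$
Combining this with (11) proves the lemma. ∎

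### Proof of Proposition 1

Let $C_2=C_2(d)$ be an integer upper bound for the number of points in $[-3,3]^d$ with pairwise distances greater than $1/200$. Put
$$\Delta=d\rho_0L,\qquad M=(6C_2+2)d\rho_0.$$

Let $Q$ be a crowded polygon of length $n$. Parametrize it periodically as $Q(i)$, $i\in\mathbb Z$, and translate it so that $Q(0)=0$ and
$$J=\{Q(0),\dots,Q(m)\}\subset[-2r,2r]^d,\qquad ML<m<n.$$

Suppose that $H(Q)<L^{-B}$, where $B$ is a sufficiently large integer. Then the probability in Lemma 7 is less than one. Fix a realization of the probes for which that event fails. For large $L$, the polygon also has no $L$-chord of length at most $d\rho_0$, since such a chord alone would have weight greater than $L^{-B}$.

*Step 1: the contact point varies slowly.* We claim that for $z,z'\in\Omega$,
$$|z-z'|\le\max(1,D(z)/100)\quad\Longrightarrow\quad\delta_Q(a(z),a(z'))\le\Delta.\tag{12}$$

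Suppose first that $|a(z)-a(z')|\ge\rho_0$. Since $\rho_0\ge300$, (7) forces $D(z)\ge100$. Lemma 6 then applies, and our choice of the probes gives $\delta_Q(a(z),a(z'))<L$.

Otherwise, a shortest lattice path from $a(z)$ to $a(z')$ has length at most $d\rho_0$. Its visits to $Q$ divide it into at most $d\rho_0$ chords. None of them is an $L$-chord, so the endpoints of each satisfy $\delta_Q<L$. This proves (12).

*Step 2: lifting to the integers.* Let $\iota(z)\in\mathbb Z/n\mathbb Z$ be the index of $a(z)$ on $Q$. To each directed lattice edge $zz'$ of $\Omega$, assign the representative of $\iota(z')-\iota(z)$ in $[-\Delta,\Delta]$. It exists by (12), and it is unique because $n>4\Delta$.

The sum of these numbers around a unit square is a multiple of $n$ of absolute value at most $4\Delta$. It is therefore zero. Unit squares generate all cycles of the box $\Omega$, so the numbers are the increments of a function $F:\Omega\to\mathbb Z$ with $F(0)=0$. This function satisfies $F\equiv\iota\pmod n$, and it changes by at most $\Delta$ along each edge.

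Let $I$ be the maximal interval of integers containing $0$ with $Q(I)\subset\Omega$. Since $a(z)=z$ on $Q$, we have $F(Q(i))=i$ for all $i\in I$. As $Q$ is periodic, $I$ must be finite. Its endpoints $i_-\le0$ and $i_+\ge m$ are mapped by $Q$ to the boundary $\partial\Omega=\{z\in\Omega:\|z\|_\infty=3r\}$.

*Step 3: too many separated points.* The graph $\partial\Omega$ is connected, because $d\ge2$. Along a path in $\partial\Omega$ from $Q(i_-)$ to $Q(i_+)$, the function $F$ goes from at most $0$ to at least $m$, in steps of size at most $\Delta$. Since $(3C_2+1)\Delta<m/2$, there are points $z_0,\dots,z_{C_2}\in\partial\Omega$ with
$$3j\Delta\le F(z_j)\le(3j+1)\Delta.$$

The vertices $a(z_j)=Q(F(z_j))$ belong to $J$. Their pairwise distances along $Q$ are at least $2\Delta$, since their indices lie in $[0,n/2]$. As $J\subset[-2r,2r]^d$, we have $|z_j-a(z_j)|\ge r$, and so $D(z_j)\ge r/2$ by (7).

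It now follows from (12) that $|z_j-z_k|>r/200$ whenever $j\ne k$. This gives $C_2+1$ points of $[-3r,3r]^d$ with pairwise distances greater than $r/200$, contradicting the choice of $C_2$. Hence $H(Q)\ge L^{-B}$. ∎
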